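\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\Aff{\mathbb{A}}
\def\cX{\mathcal{X}}
\def\cC{\mathcal{C}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\kb{\bar{k}}
\def\CH{\mathrm{CH}}
\def\Pic{\mathrm{Pic}}
\def\Br{\mathrm{Br}}
\def\Tr{\mathrm{Tr}}
\def\Hom{\mathrm{Hom}}
\def\Spec{\mathrm{Spec}\,}
\def\Lie{\mathrm{Lie}}
\def\spe{\mathrm{sp}}
\def\alb{\mathrm{alb}}
\def\dv{\mathrm{div}}
\def\eop{\hfill$\Box$\medskip}

\title{A note on the divisibility of the Albanese kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract}
\smallskip

To a character of the Chow group of zero-cycles of a $p$-adic variety with good
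reduction we attach a {\em level} and a {\em leading term}, the latter being a
differential form on the special fiber. For $p$ odd this gives explicit bounds for
the Albanese kernel modulo $p$. In particular, when the ramification index is less
than $p-1$, the Albanese kernel of an abelian variety, a product of curves or a K3
surface with good reduction is divisible. This proves a conjecture of Gazaki and
Hiranouchi for odd $p$; for $p=2$ the conjecture is false. We deduce that the
local-global conjecture for zero-cycles holds at all but finitely many primes, for
every smooth projective variety over a number field whose Albanese variety has
finite Tate--Shafarevich group.

\medskip

\begin{center}
{\bf Sur la divisibilit\'e du noyau d'Albanese}
\end{center}

{\bf R\'esum\'e}
\smallskip

\`A un caract\`ere du groupe de Chow des z\'ero-cycles d'une vari\'et\'e
$p$-adique \`a bonne r\'eduction, on associe un {\em niveau} et un {\em terme
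dominant}, qui est une forme diff\'erentielle sur la fibre sp\'eciale. Pour $p$
impair, on en tire des majorations explicites du noyau d'Albanese modulo $p$, et
une preuve d'une conjecture de Gazaki et Hiranouchi, laquelle est fausse pour
$p=2$. Il en r\'esulte que la conjecture locale-globale pour les z\'ero-cycles vaut
en presque tout nombre premier, d\`es que le groupe de Tate--Shafarevich de la
vari\'et\'e d'Albanese est fini.

\medskip

Notation:

$K$: a finite extension of $\Q_p$, with ramification index $e$ and residue degree $f$.

$R$, $\pi$, $k$: its ring of integers, a uniformizer, the residue field.

$u$: the class of $p/\pi^e$ in $k^\times$.

$R'$, $k'$: a variable finite unramified extension of $R$, and its residue field.

$\Tr$: the trace from $k'$ to $\F_p$; we identify $\F_p$ with $\frac1p\Z/\Z\subset\Q/\Z$.

$\cX$: a smooth projective $R$-scheme with geometrically connected fibers of dimension $d\geq1$.

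$X$, $Y$: its generic and special fibers.

$h^i$: the dimension of $H^0(Y,\Omega^i)$ over $k$.

$A$, $q$: the Albanese variety of $X$, and its dimension.

$A_0(X)$: the classes of degree zero in $\CH_0(X)$.

$T(X)$: the kernel of $\alb:A_0(X)\to A(K)$.

$D$: the kernel of the specialization map $\spe:\CH_0(X)\to\CH_0(Y)$.

\section{Characters of zero-cycles}

Away from $p$, the zero-cycles of $X$ are governed by those of $Y$. Saito and Sato
\cite{SS} showed that $\spe$ is an isomorphism modulo any integer prime to $p$, and
$\CH_0(Y)$ is described by unramified class field theory \cite{KS1}. At $p$ two more
things can happen. The formal group of $A$ contributes to $D$, and so may the Albanese
kernel $T(X)$. The latter is expected to be finite modulo a divisible group
\cite{CT,RS}. This was proved by Raskind and Spiess \cite{RS} for products of curves
whose Jacobians have a mixture of ordinary and multiplicative reduction, and by Gazaki
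and Leal \cite{GL} for products of elliptic curves with one supersingular factor
allowed. When $Y$ is separably rationally connected, $A_0(X)=0$ by Koll\'ar and Szab\'o
\cite{KSz}.

The finite part of $T(X)$ can be non-zero when $K$ is sufficiently ramified. Gazaki and
Hiranouchi proposed that it disappears in the absence of ramification
\cite[Conjecture 1.3(a)]{GH}:

\begin{quote}
{\em If $K/\Q_p$ is unramified and $C_1,\dots,C_r$ are smooth projective curves over
$K$, each with a rational point and a Jacobian with good reduction, then
$T(C_1\times\cdots\times C_r)$ is $p$-divisible.}
\end{quote}

They proved this for odd $p$ and products of elliptic curves with at most one
supersingular factor, and raised the same question for K3 surfaces. Certain Kummer
surfaces were then treated by Gazaki and Love \cite{GLo}. Already for two supersingular
elliptic curves the problem has remained open; see \cite{DLP} for recent progress. Its
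interest is partly global. A variety over a number field has good reduction over an
unramified field at almost all places, and the local-global conjecture of
Colliot-Th\'el\`ene--Sansuc and Kato--Saito \cite{CTS,KS2} involves the Albanese kernels
at all of these places at once.

The results on products of curves rest on computations with symbols, which depend on
the type of the reduction. We shall work with the dual group. For those characters of
$\CH_0(X)$ which come from the Brauer group, Bright and Newton \cite{BN} showed that
the variation of the character on small discs is measured by Kato's refined Swan
conductor, a pair consisting of a $2$-form and a $1$-form on $Y$. We cannot assume that
a character comes from a Brauer class, so we construct the two forms directly, from the
restrictions of the character to curves. The shape of Proposition \ref{lead} below is
taken from \cite{BN}. The idea of measuring the ramification of a character of
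zero-cycles on curves belongs to higher-dimensional class field theory, where it is due
to Wiesend \cite{Wi} and to Kerz and Saito \cite{KeS}.

\medskip

By a {\em character} of an abelian group we mean a homomorphism to $\Q/\Z$ with finite
image. A point $x\in\cX(R')$ has a class $[x]\in\CH_0(X)$, of degree $[k':k]$, and for a
character $\chi$ of $\CH_0(X)$ we put $\chi(x)=\chi([x])$. The ring $R'$ is kept fixed
within any one formula. A bar denotes reduction modulo $\pi$. If $v$ is a $k'$-rational
tangent vector to $Y$ at $\bar x$ and $j\geq1$, we write $x+\pi^jv$ for any point of
$\cX(R')$ which agrees with $x$ modulo $\pi^j$ and differs from it by $v$ modulo
$\pi^{j+1}$.

A {\em test curve} is a flat projective scheme $\cC$ over some $R'$, whose special fiber
$C$ is reduced of pure dimension one, together with an $R$-morphism $g:\cC\to\cX$. The
first Chern class on the generic fiber, followed by $g_*$, gives a map
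$\Pic(\cC)\to\CH_0(X)$, through which we let $\chi$ act on $\Pic(\cC)$. By Grothendieck's
existence theorem, $\Pic(\cC)$ is also the Picard group of the formal completion. For
$i\geq1$ let $U^i\subset\Pic(\cC)$ be the image of $H^1(C,1+\pi^i\cO)$, where $\cO$ is
the structure sheaf of the completion. Thus $U^1$ is the kernel of $\Pic(\cC)\to\Pic(C)$.
We need two properties of this filtration.

(A) The map $1+\pi^ia\mapsto\bar a$ induces a surjection $H^1(C,\cO_C)\to U^i/U^{i+1}$.
Let $y,y'\in\cC(R')$ pass through the same smooth point of $C$, and let $s$ be a local
coordinate with $s(y)=0$ and $s(y')=\pi^ic$. The divisor $y'-y$ has local equation
$1-\pi^ic/s$. So it lies in $U^i$, and its class is the image of the principal part
$-\bar c/s$.

(B) The group $U^1$ is $\ell$-divisible for $\ell\neq p$. For $i>e/(p-1)$, the $p$-th
power map is an isomorphism $1+\pi^i\cO\to1+\pi^{i+e}\cO$. Hence $pU^i=U^{i+e}$, and on
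graded pieces this map is induced by multiplication by $u$ on $H^1(C,\cO_C)$.

By (B), for each character $\chi$ there is an $n\geq0$ such that $\chi$ kills $U^{n+1}$
on every test curve. The least such $n$ is the {\em level} of $\chi$. We write $F_n$ for
the group of characters of level at most $n$. Characters of order prime to $p$ lie in $F_0$.

Let $\chi\in F_n$ with $n\geq1$. On each test curve, $\chi$ induces a map
$H^1(C,\cO_C)\to\F_p$. By Serre duality this is given by a section $\omega_\cC$ of the
dualizing sheaf of $C$. By (A) we may choose the sign so that
\begin{equation}\label{curve}
\chi\bigl(g(y+\pi^nw)\bigr)-\chi\bigl(g(y)\bigr)=\Tr\,\omega_\cC(w)
\end{equation}
for every $y\in\cC(R')$ through a smooth point and every tangent vector $w$ to $C$ at
$\bar y$. The formation of $\omega_\cC$ commutes with enlarging $R'$, because the norm on
$1+\pi^n\cO$ induces the trace on $\cO_C$. The dualizing sheaf of $C$ is torsion-free, so
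$\chi$ lies in $F_{n-1}$ if and only if every $\omega_\cC$ vanishes at all smooth points.

Our main supply of test curves comes from a theorem of Kedlaya \cite[Theorem 1]{Ke}: given
an ample line bundle $L$ on $Y$ and a closed point of $Y$, there is a finite morphism
$Y\to\PP^d_k$, defined by sections of a power of $L$, which is \'etale over $\Aff^d$ and
sends the given point into $\Aff^d$. Take for $L$ the restriction of an ample bundle on
$\cX$, with $H^1(Y,L^m)=0$ for all $m\geq1$. The sections then lift, and define a finite
morphism
$$\rho:\cX\to\PP^d_R,$$
which is flat since both schemes are regular. Let $V\subset Y$ be the inverse image of
$\Aff^d_k$. The open sets $V$ obtained in this way cover $Y$. At the points of $V$ the map
$\rho$ is \'etale, so the coordinates $t_1,\dots,t_d$ of $\Aff^d$ are coordinates on each
residue disc. We use them to identify tangent vectors with elements of $\kb^d$.

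Call $\gamma\in R'[s]^d$ {\em admissible} if $\gamma$ and $\bar\gamma$ have the same degree,
and this degree is positive. Then $\gamma$ extends to a morphism
$\PP^1_{R'}\to\PP^d_{R'}$, and we put
$$\cC_\gamma=\cX\times_{\PP^d_R}\PP^1_{R'}.$$
Its special fiber $C_{\bar\gamma}$ depends only on $\bar\gamma$. It is finite and flat over
$\PP^1$ and \'etale over $\Aff^1$, hence reduced. So $\cC_\gamma$ is a test curve, and $s$
is a local coordinate at every point over $\Aff^1$. We write $\omega_\gamma$ for
$\omega_{\cC_\gamma}$.

In particular, let $x\neq x'$ be points of $\cX(R')$ with the same reduction, lying in $V$.
Write $\rho(x')=\rho(x)+\pi^jv$ with $\bar v\neq0$, and let $\gamma(s)=\rho(x)+vs$. Then
$(x,0)$ and $(x',\pi^j)$ are sections of $\cC_\gamma$ through the same smooth point. We
call $\cC_\gamma$ the {\em line} through $x$ and $x'$.

\begin{lem}\label{points}
Let $n\geq0$. A character $\chi$ lies in $F_n$ if and only if $\chi(x)=\chi(x')$ whenever
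$x,x'\in\cX(R')$ are congruent modulo $\pi^{n+1}$, for all $R'$.
\end{lem}

{\em Proof.} For necessity, apply (A) to the line through $x$ and $x'$. Conversely, if
$\chi$ has level $m>n$, then some $\omega_\cC$, formed at level $m$, is non-zero at a smooth
point. After enlarging $R'$, formula (\ref{curve}) gives two points congruent modulo $\pi^m$
at which $\chi$ differs. \eop

We next identify $F_0$. This uses smooth test curves, which we get from the Bertini theorem
of Altman and Kleiman \cite[Theorem 7]{AK}. Let $W$ be smooth and projective over an infinite
field, let $Z\subset W$ be a closed subscheme, and let $Z_j$ be the locus where $\Omega^1_Z$
has rank $j$. If $\dim Z_j+j<\dim W$ for all non-empty $Z_j$, then a general hypersurface of
large degree containing $Z$ has smooth intersection with $W$.

\begin{lem}\label{smooth}
(a) The images of the groups $\Pic(\cC)$, for smooth test curves $\cC$, generate $\CH_0(X)$.

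(b) The zero-cycles on $Y$ which are rationally equivalent to zero are generated by the direct
images of principal divisors on the special fibers of smooth test curves.
\end{lem}

{\em Proof.} We make each construction over the maximal pro-$\ell$ extension of $k$, which is
infinite. It descends to some $k'$ of $\ell$-power degree, and so proves the assertion after
multiplication by a power of $\ell$. Taking $\ell=2$ and $\ell=3$ removes this factor.

(a) Let $x$ be a closed point of $X$. The ring of integers $O$ of its residue field is generated
over $R$ by one element. With $x$, this element gives a closed immersion
$\Spec O\to\cX\times\PP^1$. The special fiber of $\Spec O$ is finite, with differentials of rank
at most one. It therefore lies on a smooth curve cut out in $Y\times\PP^1$ by hypersurfaces of
large degree. As $O$ is flat, Serre vanishing lets us lift these to hypersurfaces containing
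$\Spec(O\otimes_RR')$. They cut out a smooth test curve, on which $\Spec(O\otimes_RR')$ is a
Cartier divisor with image $[k':k]\,x$.

(b) Let $Z$ be the normalization of a curve in $Y$, and let $h$ be a non-zero rational function
on $Z$. Embed $Z$ in $Y\times\PP^N$ over $Y$, with $N\geq3$. It lies on a smooth surface $S$ cut
out by hypersurfaces. A smooth hypersurface section of $S$ lifts, by lifting equations, to a smooth
test curve in $\cX\times\PP^N$. So it suffices to write $\dv_Z(h)$ as a sum of principal divisors
on such sections.

Choose a hypersurface section $H=Z+Z'$ of $S$ such that $Z'$ has no component in common with $Z$.
Let $z$ and $z'$ be the tautological sections of $\cO(Z)$ and $\cO(Z')$. For $m$ large there are
$\sigma_1,\sigma_2\in H^0(S,\cO(m)(-Z'))$, non-zero on each component of $Z$, with
$\sigma_1/\sigma_2=h$ on $Z$. For general $\tau\in H^0(S,\cO(m)(-Z))$, consider the hypersurface
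sections
$$B_i:\ \tau z+\sigma_iz'=0\qquad(i=1,2).$$
They are smooth off $Z$ by the usual Bertini theorem. The set $B_i\cap Z$ is finite and independent
of $\tau$. At a point $P$ of it, the differential of the equation is $\tau(P)\,dz+d(\sigma_iz')$,
which is non-zero for general $\tau$. So $B_1$ and $B_2$ are smooth. They contain no component of
$H$, and their equations agree on $Z'$. Let $H'$ be a general hypersurface section of the same degree
as $H$. Then
$$\dv_Z(h)=(B_1-B_2)\cdot H=B_1\cdot(H-H')-B_2\cdot(H-H')+(B_1-B_2)\cdot H',$$
and the three terms are principal divisors on $B_1$, $B_2$ and $H'$. \eop

The following argument lifts closed points, as in the construction of the inverse of the restriction
map by Kerz, Esnault and Wittenberg \cite{KEW}. For characters of order prime to $p$ the conclusion
is contained in \cite{SS}.

\begin{prop}\label{zero}
$F_0$ is the group of characters which vanish on $D$.
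\end{prop}

{\em Proof.} The map $\spe$ is surjective by Hensel's lemma. It commutes with Chern classes and proper
direct images, so it kills $U^1$ on every test curve. Hence characters vanishing on $D$ lie in $F_0$.

Conversely, let $\chi\in F_0$. For a closed point $y$ of $Y$, put $\bar\chi(y)=\chi(x)$, where $x$ is a
lift of $y$ over the unramified extension with residue field $k(y)$. By Lemma \ref{points} this is well
defined, and $\chi(x)=\bar\chi(\spe[x])$ for every $x\in\cX(R')$ and every $R'$. Let $\cC$ be a smooth
test curve, let $\mathcal{L}\in\Pic(\cC)$, and let $E$ be a divisor representing $\mathcal{L}|_C$. Lift
the points of $E$ to unramified points of $\cC$. The resulting divisor differs from $\mathcal{L}$ by an
element of $U^1$, so $\chi(\mathcal{L})=\bar\chi(g_*E)$. Taking $\mathcal{L}$ trivial and using Lemma
\ref{smooth}(b), we see that $\bar\chi$ factors through $\CH_0(Y)$. Then $\chi=\bar\chi\circ\spe$ by
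Lemma \ref{smooth}(a). \eop

\section{The $p$-part of the Albanese kernel}

From now on $p$ is odd, except in the Example below.

We first assemble the differentials $\omega_\cC$ into forms on $Y$. Fix $n\geq1$ and $\chi\in F_n$. For
$x\in\cX(R')$ and a $k'$-rational tangent vector $v$ at $\bar x$, there is a unique $b(x,v)\in k'$ such that
\begin{equation}\label{bdef}
\chi(x+\pi^ncv)-\chi(x)=\Tr\bigl(c\,b(x,v)\bigr)\qquad\mbox{for all }c\in k'.
\end{equation}
Indeed, for $v\neq0$ this follows from (\ref{curve}) on a line through $x$ with direction $v$. The same
description shows that $b(x,v)$ does not change when $R'$ is enlarged. So $b(x,v)\in\kb$ is defined for
all unramified points $x$ and all tangent vectors $v$ over $\kb$. It is additive in $\chi$,
Galois-equivariant, and satisfies $b(x,cv)=c\,b(x,v)$. Comparing (\ref{curve}) and (\ref{bdef}) gives
\begin{equation}\label{restrict}
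\omega_\cC(w)=b\bigl(g(y),dg(w)\bigr)
\end{equation}
on every test curve. The left side depends on the section $y$ only through $\bar y$; this is the source
of all the constraints on $b$. Note also that $b=0$ if and only if $\chi\in F_{n-1}$.

\begin{prop}\label{lead}
For each $n\geq1$ there are homomorphisms
$$\alpha_n:F_n\to H^0(Y,\Omega^2),\qquad\beta_n:\ker\alpha_n\to H^0(Y,\Omega^1),$$
characterized by $b(x+\pi w,v)-b(x,v)=\alpha_n(\chi)(w,v)$ and by $b(x,v)=\beta_n(\chi)(v)$
respectively. They have the following properties.

(i) The kernel of $\beta_n$ is $F_{n-1}$.

(ii) $\alpha_n=0$ unless $p$ divides $n+1$.

(iii) Let $n>pe/(p-1)$ and $\chi\in F_n$. Then $p\chi\in F_{n-e}$ and
$\alpha_{n-e}(p\chi)=u\,\alpha_n(\chi)$. If $\chi$ has level $n$, then $p\chi$ has level $n-e$.
\end{prop}

{\em Proof.} Applying (\ref{restrict}) to the two sections of the line through $x$ and $x+\pi^jv$, we get
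\begin{equation}\label{line}
b(x+\pi^jv,v)=b(x,v)\qquad(j\geq1).
\end{equation}
If $x\equiv x'$ modulo $\pi^2$, a point of the form $x+\pi v$ is also of the form $x'+\pi v$. So
(\ref{line}) shows that $b(x,v)$ depends only on $x$ modulo $\pi^2$.

Next, $b(x,v)$ is linear in $v$. For $n\geq2$, move from $x$ to $x+\pi^nc(v+w)$ through $x+\pi^ncv$. This
point is congruent to $x$ modulo $\pi^2$, so (\ref{bdef}) gives $b(x,v+w)=b(x,v)+b(x,w)$. For $n=1$, put
$\phi(v)=\chi(x+\pi v)-\chi(x)=\Tr\,b(x,v)$, and let $v_\pm=(v\pm w)/2$. Then
$$\phi(v)-\phi(v_+)=\Tr\,b(x+\pi v_+,v_-)=-\bigl(\phi(w)-\phi(v_+)\bigr).$$
Hence $\phi(v)+\phi(w)=2\phi(v_+)=\phi(v+w)$. Replacing $v,w$ by $cv,cw$ gives the linearity.

Now put $\alpha(w,v)=b(x+\pi w,v)-b(x,v)$, which is linear in $v$. By (\ref{line}), applied to $x+\pi w'$
and $x+\pi w$,
$$\alpha(w,w-w')=\alpha(w',w-w').$$
Taking $w'=0$ gives $\alpha(w,w)=0$, and then the general case gives $\alpha(w,w')=-\alpha(w',w)$. So
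$\alpha$ is bilinear and alternating. By bilinearity it depends only on $\bar x$. We thus have a $2$-form at
each point of $Y(\kb)$. If all of these vanish, then $b(x,\cdot)$ depends only on $\bar x$, and we have a
$1$-form $\beta$ at each point. It remains to show that they vary algebraically.

\medskip

{\bf Claim:} {\em Let $\theta$ assign a cotangent vector to each point of $V(\kb)$. Suppose that for every
non-constant $\gamma\in\kb[s]^d$, the pull-back of $\theta$ to $C_\gamma$ agrees, at the points over $\Aff^1$,
with a global section of the dualizing sheaf of $C_\gamma$. Then $\theta$ is a regular $1$-form on $V_{\kb}$.}

\medskip

{\em Proof.} Let $h$ be a regular function on $V_{\kb}$. It extends to a section of $\rho^*\cO(N)$ for some $N$.
Define functions $g_1,\dots,g_d$ on $\kb^d$ by
$$\sum_{\rho(y)=t}h(y)\,\theta(y)=\sum_ig_i(t)\,dt_i.$$
If $\gamma$ has degree $m$, the trace of $h\theta$ from $C_\gamma$ to $\PP^1$ is a section of
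$\Omega^1_{\PP^1}(Nm\cdot\infty)$. Therefore
\begin{equation}\label{poly}
\sum_ig_i(\gamma(s))\,\gamma_i'(s)\quad\mbox{is a polynomial in $s$ of degree at most $Nm$.}
\end{equation}
Apply this to
$$\gamma(s)=\bigl((c_1+\lambda_1s)^p,\dots,(c_{d-1}+\lambda_{d-1}s)^p,\ c_d+s\bigr),$$
whose derivative is $(0,\dots,0,1)$. We find that the function $g_d(\xi_1^p,\dots,\xi_{d-1}^p,\xi_d)$ is a
polynomial of degree at most $Np$ on every line with direction $(\lambda_1,\dots,\lambda_{d-1},1)$. These
directions contain a basis, so by Lagrange interpolation the function is a polynomial in $\xi$. Hence $g_d^p$ is
a polynomial in $t$. By symmetry, so is $P_i=g_i^p$ for every $i$.

Now apply (\ref{poly}) to $\gamma(s)=t+sv$. It says that $\sum_iP_i(t+sv)\,v_i^p$ is the $p$-th power of a
polynomial in $s$. Differentiating at $s=0$ gives
$$\sum_{i,j}\frac{\partial P_i}{\partial t_j}(t)\,v_jv_i^p=0\qquad\mbox{for all }t,v.$$
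The monomials $v_jv_i^p$ are distinct, so all the partial derivatives vanish. Thus each $P_i$ is the $p$-th power
of a polynomial, and each $g_i$ is a polynomial.

Write $\theta=\sum\theta_i\,dt_i$. We have shown that the trace of $h\theta_i$ along $\rho$ is a polynomial for
every $h$. Since $V\to\Aff^d$ is finite \'etale, its trace pairing is perfect, so there is a regular function
$\theta_i'$ such that $h\theta_i'$ and $h\theta_i$ have the same trace for every $h$. Regular functions separate
the points of each fiber, so $\theta_i=\theta_i'$. \eop

Any non-constant element of $\kb[s]^d$ lifts to an admissible $\gamma$. Let $w$ be a constant vector. The test
curves $\cC_\gamma$ and $\cC_{\gamma+\pi w}$ have the same special fiber. A section $(x,s)$ of the first has the
same reduction as a section $(x+\pi\bar w,s)$ of the second. By (\ref{restrict}), the pull-back of
$\alpha(\bar w,\cdot)$ is therefore $\omega_{\gamma+\pi w}-\omega_\gamma$. By the Claim, $\alpha$ is regular on
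$V_{\kb}$. If $\alpha=0$, the pull-back of $\beta$ is $\omega_\gamma$, and $\beta$ is regular on $V_{\kb}$. The
sets $V$ cover $Y$ and $b$ is Galois-equivariant, so these are global forms on $Y$. This defines $\alpha_n$ and
$\beta_n$, and (i) is clear.

For (ii), suppose that $p\nmid n+1$, and take $R'$ to contain the group $\mu$ of $(n+1)$-st roots of unity. Let
$x\in\cX(R')$ reduce into $V$, and let $v,w\in R'^d$ have linearly independent reductions. Consider the admissible
curves
$$\gamma_0(s)=\rho(x)+ws,\qquad\gamma_1(s)=\rho(x)+ws+vs^n.$$
For $\zeta\in\mu$ let $x_j(\zeta)$ be the point of the residue disc of $x$ with coordinates $\gamma_j(\pi\zeta)$.
On $\cC_{\gamma_j}$ the divisor
$$\sum_{\zeta\in\mu}\bigl(x_j(\zeta),\pi\zeta\bigr)-(n+1)(x,0)$$
has local equation $1-\pi^{n+1}/s^{n+1}$, so it lies in $U^{n+1}$. Hence
$\sum_\zeta\chi(x_j(\zeta))=(n+1)\chi(x)$ for both $j=0$ and $j=1$. On the other hand,
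$x_0(\zeta)=x+\pi\zeta\bar w$ and $x_1(\zeta)=x_0(\zeta)+\pi^n\zeta^n\bar v$, so
$$\chi(x_1(\zeta))-\chi(x_0(\zeta))=\Tr\bigl(\zeta^nb(x,\bar v)+\zeta^{n+1}\alpha(\bar w,\bar v)\bigr).$$
Summing over $\zeta$, and using $\sum\zeta^n=0$, we get $(n+1)\,\Tr\,\alpha(\bar w,\bar v)=0$. As $\bar v$ may be
scaled by any element of $k'^\times$, we conclude that $\alpha=0$.

For (iii), we have $n-e>e/(p-1)$. By (B), $p\chi$ lies in $F_{n-e}$, and its differentials at level $n-e$ are the
$u\,\omega_\cC$. So its function $b$ is $u$ times that of $\chi$. \eop

We can now return to the Albanese kernel. By the Lang--Weil estimates and Hensel's lemma, $X$ has a zero-cycle of
degree one, and we use it as base point for an Albanese morphism $a:X\to A$. The variety $A$ has good reduction, by
the criterion of N\'eron--Ogg--Shafarevich. So $a$ extends to a morphism $\cX\to\cA$ to an abelian scheme. Let
$\cA^n$ be the kernel of $\cA(R)\to\cA(R/\pi^n)$, and put
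$$T_0=T(X)\cap D=\ker\bigl((a_*,\spe):\CH_0(X)\to A(K)\times\CH_0(Y)\bigr).$$

Kato and Saito \cite[Theorem 1, Proposition 9]{KS1} proved that $A_0(Y)$ is finite, and that the order of the
Albanese kernel of $Y$ divides that of the finite group scheme $\Pic^\tau_Y/(\Pic^0_Y)_{\mathrm{red}}$. Thus $T_0$
has finite index in $T(X)$. If $\Pic^0_{\cX/R}$ is an abelian scheme, then $\cA_k$ is the Albanese variety of $Y$,
and $T(X)/T_0$ embeds in the Albanese kernel of $Y$. In particular,
\begin{equation}\label{tau}
T(X)=T_0\quad\mbox{if $\Pic^\tau_{\cX/R}$ is an abelian scheme.}
\end{equation}

\begin{thm}\label{main}
Let $p$ be odd. The group $T_0$ is $\ell$-divisible for every prime $\ell\neq p$, and satisfies the following
bounds.

(a) If $e<p-1$, then
$$\dim_{\F_p}T_0/pT_0\leq[K:\Q_p]\,(h^1-q).$$

(b) If $a^*:H^0(\cA_k,\Omega^1)\to H^0(Y,\Omega^1)$ is an isomorphism, then, for any $e$,
$$\dim_{\F_p}T_0/pT_0\leq f\left\lfloor\frac{e}{p-1}\right\rfloor h^2.$$
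\end{thm}

{\em Proof.} We begin with two observations.

First, $a_*(D)$ is an open subgroup of $\cA^1$. It lies in $\cA^1$ because $a_*$ commutes with specialization. A
smooth linear curve section of $X$ has a Jacobian which surjects onto $A$, so $a_*(A_0(X))$ is open in $A(K)$; and
$D$ has finite index in $A_0(X)$. It follows that the image $I$ of $(a_*,\spe)$ has finite index in
$A(K)\times\CH_0(Y)$. The torsion subgroups of $I$ and of $\CH_0(Y)$ are finite.

Second, let $M\subset M'$ be abelian groups such that the torsion of $M'/M$ is killed by an integer $c\geq1$. Then
$M\cap c\ell M'\subset\ell M$ for any prime $\ell$. So every homomorphism $M\to\Z/\ell$ extends to a character of
$M'$, which we may take of $\ell$-power order. This applies to $D$ and to $T_0$ inside $\CH_0(X)$.

For $\ell\neq p$, a character of $\ell$-power order lies in $F_0$, and so vanishes on $D$ by Proposition
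\ref{zero}. Hence $D$ is $\ell$-divisible. So is $T_0$, since $D/T_0=a_*(D)$ is a pro-$p$ group and has no
$\ell$-torsion.

(a) Let $G$ be the group of characters $\chi$ with $p\chi\in F_0$. By Proposition \ref{zero} and the second
observation, $G/F_0=\Hom(D,\Z/p)$. By Proposition \ref{lead}(iii), an element of $G$ has level at most $pe/(p-1)$,
which is less than $e+1$. For $1\leq n\leq e$ we have $n+1<p$, so $\alpha_n=0$ and $\beta_n$ embeds $F_n/F_{n-1}$
in $H^0(Y,\Omega^1)$. Therefore
$$\dim_{\F_p}D/pD\leq efh^1.$$
Since $e<p-1$, the logarithm identifies $\cA^1$ with $\pi\,\Lie(\cA)$. So $D/T_0$ is a free $\Z_p$-module of rank
$efq$. In particular it is torsion-free, and $\dim T_0/pT_0=\dim D/pD-efq$. This proves (a).

(b) Let $\lambda$ be a character of $A(K)$ which is trivial on $\cA^{n+1}$, with $n\geq1$. On
$\cA^n/\cA^{n+1}=\Lie(\cA_k)$ it is given by $\Tr_{k/\F_p}\circ\eta$ for an invariant $1$-form $\eta$ on $\cA_k$,
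and every $\eta$ arises from some $\lambda$. For $x\in\cX(R')$, the point $a_*[x]$ is the norm of $a(x)\in\cA(R')$,
and the norm induces the trace on the Lie algebra. Hence $\lambda a_*\in F_n$ by Lemma \ref{points}, and
$$\lambda a_*(x+\pi^nv)-\lambda a_*(x)=\Tr\,(a^*\eta)(v).$$
That is, $\alpha_n(\lambda a_*)=0$ and $\beta_n(\lambda a_*)=a^*\eta$. If $\lambda$ is trivial on $\cA^1$, then
$\lambda a_*\in F_0$.

Every character of $A(K)$ is trivial on some $\cA^{n+1}$. Let $\Lambda$ be the group generated by $F_0$ and all the
$\lambda a_*$. Since $a^*$ is injective, $\lambda a_*$ lies in $F_n$ only if $\lambda$ is trivial on $\cA^{n+1}$.
Since $a^*$ is also surjective, we obtain for every $n\geq1$
\begin{equation}\label{Lambda}
\alpha_n(\Lambda\cap F_n)=0,\qquad\beta_n(\Lambda\cap F_n)=H^0(Y,\Omega^1).
\end{equation}
A character of $I$ extends to one of $A(K)\times\CH_0(Y)$, so $\Lambda$ is exactly the group of characters vanishing
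on $T_0$. Let $G$ now be the group of characters $\chi$ with $p\chi\in\Lambda$. By the second observation,
$G/\Lambda=\Hom(T_0,\Z/p)$.

Filter $G/\Lambda$ by the images of the groups $G\cap F_n$. The image of $G\cap F_0$ is zero. If $\chi\in G\cap F_n$
and $\alpha_n(\chi)=0$, then by (\ref{Lambda}) we can move $\chi$ into $F_{n-1}$ by subtracting an element of
$\Lambda$. So the $n$-th graded piece is a quotient of $\alpha_n(G\cap F_n)$, and has dimension at most $fh^2$. It
vanishes unless $p\mid n+1$, by Proposition \ref{lead}(ii). It also vanishes when $n>pe/(p-1)$, because then
$$u\,\alpha_n(\chi)=\alpha_{n-e}(p\chi)=0$$
by Proposition \ref{lead}(iii) and (\ref{Lambda}). Only the levels $n=pj-1\leq pe/(p-1)$ remain. For an integer
$j\geq1$ this inequality is equivalent to $(p-1)j\leq e$, and (b) follows. \eop

\begin{cor}\label{cor}
Let $p$ be odd.

(a) If $e<p-1$ and $\cX$ is an abelian scheme, a family of K3 surfaces, or a complete intersection of dimension
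$d\geq2$ in projective space, then $T(X)$ is divisible.

(b) If $e<p-1$ and $C_1,\dots,C_r$ are smooth projective curves over $K$, each with a rational point and a Jacobian
with good reduction, then $T(C_1\times\cdots\times C_r)$ is divisible. In particular the conjecture of Gazaki and
Hiranouchi holds for odd $p$.

(c) If $\cX$ is a complete intersection of dimension $d\geq3$ in projective space, then $A_0(X)$ is divisible,
whatever the value of $e$.
\end{cor}

{\em Proof.} In (a) and (c), $\Pic^\tau_{\cX/R}$ is an abelian scheme (possibly zero) and $h^1=q$; for K3 surfaces
the vanishing of $h^1$ is the theorem of Rudakov and Shafarevich. In (c) we have moreover $h^1=h^2=0$. So both follow
from Theorem \ref{main} and (\ref{tau}).

For (b), Raskind and Spiess \cite[Theorem 2.2, Corollary 2.4.1]{RS} identify $T(C_1\times\cdots\times C_r)$ with a
direct sum of Somekawa groups $K(K;J_1,\dots,J_\nu)$, where $\nu\geq2$ and the $J_i$ are among the Jacobians. Put
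$J=J_1\times\cdots\times J_\nu$. Sending a closed point $x=(x_1,\dots,x_\nu)$ to the symbol
$\{x_1,\dots,x_\nu\}_{K(x)/K}$ defines a homomorphism from $\CH_0(J)$ to this group, by the reciprocity relation in
its definition \cite{So}. For a finite extension $L/K$ and points $x_i\in J_i(L)$, the direct image of the cycle
$([x_1]-[0])\times\cdots\times([x_\nu]-[0])$ lies in $T(J)$ and maps to $\{x_1,\dots,x_\nu\}_{L/K}$. Such symbols
generate. So the Somekawa group is a quotient of $T(J)$, which is divisible by (a). \eop

{\bf Example.} The condition $e<p-1$ cannot be weakened. The computation is of a familiar kind; compare \cite{HH}. Let
$p$ be any prime and $K=\Q_p(\zeta_p)$, so that $e=p-1$. Let $\cE/R$ be the canonical lift of an elliptic curve over
$\F_p$ with trace of Frobenius $1$, and let $E$ be its generic fiber. Then $\cE[p]\cong\mu_p\times\Z/p$. By Lang's
theorem $E(K)/p=H^1_{\mathrm{fppf}}(R,\cE[p])$, which contains $R^\times/(R^\times)^p$. The Galois symbol
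\cite[Proposition 1.5]{So}, followed by the projection to $\mu_p$, gives a map
$$T(E\times E)/p\cong K(K;E,E)/p\longrightarrow H^2(K,\mu_p^{\otimes2})$$
whose image contains the Hilbert symbol of any two units. The extension $K(\zeta_{p^2})/K$ is ramified, so some unit is
not a norm from it, and the Hilbert symbol of that unit with $\zeta_p$ is non-trivial. Hence $T(E\times E)$ is not
$p$-divisible. For odd $p$, the bound of Theorem \ref{main}(b) is thus attained. For $p=2$ we have $K=\Q_2$, and the
conjecture of Gazaki and Hiranouchi fails.

\medskip

Finally we draw the global consequence. Changing notation, let $X$ be a smooth, projective, geometrically connected
variety over a number field $F$, with Albanese variety $A$. Let $v$ run over the finite places, and put
$X_v=X\otimes F_v$. For an odd prime $\ell$ write $\widehat M=\varprojlim M/\ell^nM$, and write $M\{\ell\}$ for the
$\ell$-primary torsion. The $\ell$-part of the conjecture of \cite{CTS,KS2} asserts the exactness of the complex given
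by the Brauer--Manin pairing,
$$\widehat{\CH_0(X)}\longrightarrow\prod_v\widehat{\CH_0(X_v)}\longrightarrow\Hom\bigl(\Br(X)\{\ell\},\Q/\Z\bigr).
\eqno(E_\ell)$$
The archimedean places do not appear because $\ell$ is odd.

\begin{thm}\label{global}
(a) Let $c$ be the order of the torsion subgroup of the geometric N\'eron--Severi group of $X$. For all but finitely many
$v$, the group $T(X_v)$ has a divisible subgroup of index dividing $c$.

(b) There is a finite set $\Sigma$ of primes such that, for $\ell\notin\Sigma$, the map
$\widehat{A_0(X_v)}\to\widehat{A(F_v)}$ is an isomorphism for every $v$.

(c) For $\ell\notin\Sigma$, the complex $(E_\ell)$ is exact provided that the $\ell$-primary part of the
Tate--Shafarevich group of $A$ is finite. In particular, if $H^1(X,\cO_X)=0$, it is exact for all but finitely many $\ell$.
\end{thm}

{\em Proof.} Spread $X$ out over a ring of $S$-integers. After enlarging the finite set $S$, the following hold at every
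$v\notin S$. The place $v$ is unramified and odd. The model is smooth and projective, with $h^1=q$. Its $\Pic^\tau$ is an
extension of a finite \'etale group scheme of order $c$ by an abelian scheme. Then $T_0$ is divisible by Theorem
\ref{main}(a), and its index in $T(X_v)$ divides $c$ by the result of Kato and Saito. This proves (a).

Choose a smooth, geometrically connected curve $\Gamma\subset X$ whose Jacobian $J$ surjects onto $A$. There is a
homomorphism $A\to J$ whose composite with this surjection is multiplication by some $m\geq1$. Let $z_0$ be a zero-cycle on
$\Gamma$ of degree $\delta\geq1$. For any extension $F'/F$, the group $J(F')/\Pic^0(\Gamma_{F'})$ is killed by $\delta$. So
the cokernel of $A_0(X_{F'})\to A(F')$ is killed by $m\delta$. With (a), this gives the isomorphism in (b) for $v\notin S$
and $\ell\nmid cm\delta$. For each $v\in S$, the group $A(F_v)$ is $\ell$-divisible for almost all $\ell$. The same is true of
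$A_0(X_v)$, by the theorem of Saito and Sato combined with de Jong's alterations \cite[Theorem 0.3, Corollary 0.4]{SS}. Let
$\Sigma$ consist of these exceptions for $v\in S$ and of the primes dividing $2cm\delta$. This proves (b).

For (c), let $(z_v)$ be orthogonal to $\Br(X)\{\ell\}$. Orthogonality to $\Br(F)\{\ell\}$ shows that the $z_v$ all have the
same degree in $\Z_\ell$. Subtracting a $\Z_\ell$-multiple of $z_0$, we may assume that $z_v\in\widehat{A_0(X_v)}$. The
morphism $X\to A$ given by $x\mapsto\alb(\delta x-z_0)$ induces $\delta\cdot\alb$ on cycles of degree zero. Pull back along it
the Brauer classes on $A$ which come from $H^1(F,A^\vee)\{\ell\}$. On these classes the Brauer--Manin pairing agrees, up to
sign, with the Tate pairing \cite{Ma}. So $(\alb\,z_v)$ is orthogonal to $H^1(F,A^\vee)\{\ell\}$. When the $\ell$-primary part
of the Tate--Shafarevich group is finite, the Cassels--Tate sequence
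$$\widehat{A(F)}\longrightarrow\prod_v\widehat{A(F_v)}\longrightarrow\Hom\bigl(H^1(F,A^\vee)\{\ell\},\Q/\Z\bigr)$$
is exact \cite[I, \S6]{Mi}. Hence $(\alb\,z_v)$ comes from $\widehat{A(F)}=A(F)\otimes\Z_\ell$. As $\ell\nmid m\delta$, it
comes from an element of $\widehat{A_0(X)}$, and by (b) this element maps to $(z_v)$. \eop

{\bf Remark.} The proof of Theorem \ref{main} never distinguishes ordinary from supersingular reduction. The type of the
reduction can only affect which $2$-forms occur as values of $\alpha_n$, and we have not determined these. Oddness of $p$
enters Proposition \ref{lead} at one point, the linearity of $b(x,v)$ at level one. Theorem \ref{global} says nothing about the
primes in $\Sigma$. There the local Albanese kernels need not be $\ell$-divisible, and one may have to construct global cycles
in order to prove $(E_\ell)$.

\begin{thebibliography}{99}

\bibitem{AK} A. Altman and S. Kleiman, {\em Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979).

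\bibitem{BN} M. Bright and R. Newton, {\em Evaluating the wild Brauer group}, Invent. Math. 234 (2023).

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, {\em L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux 7 (1995).

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, {\em On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch}, Duke Math. J. 48 (1981).

\bibitem{DLP} A. De Las Penas Castano, {\em Zero cycles on products of elliptic curves over local fields with supersingular reduction}, arXiv:2512.00568.

\bibitem{GH} E. Gazaki and T. Hiranouchi, {\em Divisibility results for zero-cycles}, arXiv:2004.05255.

\bibitem{GL} E. Gazaki and I. Leal, {\em Zero-cycles on a product of elliptic curves over a $p$-adic field}, arXiv:1802.03823.

\bibitem{GLo} E. Gazaki and J. Love, {\em Local and local-to-global principles for zero-cycles on geometrically Kummer K3 surfaces}, arXiv:2402.12588.

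\bibitem{HH} T. Hiranouchi and S. Hirayama, {\em On the cycle map for products of elliptic curves over a $p$-adic field}, arXiv:1010.2600.

\bibitem{KS1} K. Kato and S. Saito, {\em Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).

\bibitem{KS2} K. Kato and S. Saito, {\em Global class field theory of arithmetic schemes}, Contemp. Math. 55 (1986).

\bibitem{Ke} K. Kedlaya, {\em More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005).

\bibitem{KEW} M. Kerz, H. Esnault and O. Wittenberg, {\em A restriction isomorphism for cycles of relative dimension zero}, Camb. J. Math. 4 (2016).

\bibitem{KeS} M. Kerz and S. Saito, {\em Chow group of $0$-cycles with modulus and higher-dimensional class field theory}, Duke Math. J. 165 (2016).

\bibitem{KSz} J. Koll\'ar and E. Szab\'o, {\em Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003).

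\bibitem{Ma} Yu. I. Manin, {\em Le groupe de Brauer--Grothendieck en g\'eom\'etrie diophantienne}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1.

\bibitem{Mi} J. S. Milne, {\em Arithmetic duality theorems}, 2nd ed., 2006.

\bibitem{RS} W. Raskind and M. Spiess, {\em Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields}, Compositio Math. 121 (2000).

\bibitem{SS} S. Saito and K. Sato, {\em A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. 172 (2010).

\bibitem{So} M. Somekawa, {\em On Milnor $K$-groups attached to semi-abelian varieties}, K-Theory 4 (1990).

\bibitem{Wi} G. Wiesend, {\em Class field theory for arithmetic schemes}, Math. Z. 256 (2007).

\end{thebibliography}

\end{document}
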